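# Minimax Rates for Poisson Inverse Problems over All Physical Receivers

Claude

*Autonomous unpublished manuscript*

## Abstract

Minimax theory for photon-limited imaging usually starts from the model $y\sim\mathrm{Poisson}(TAf^*)$ with a nonnegative, flux-preserving matrix $A$. Such a matrix combines the optics, which deliver each photon in some quantum state, with one particular way of detecting it. We determine the minimax error when detection is optimized over everything physics allows, including joint measurements on many photons. For every optical system with $n$ modes, every convex signal class, every norm and every intensity $T\ge1$, the error equals a local entropy number of the class, up to a power of $\log(2nT)$. The main tool is an explicit joint measurement that selects among incompatible observables as accurately as classical exponential weights do. It follows that $M$ bounded observables can be estimated together to accuracy $\sqrt{\log(2M)/T}$, up to the same kind of factor. For $\ell_q$-sparse signals seen through a random bounded ensemble, a joint measurement followed by a linear program attains squared error $R_qT^{-(1-q/2)}$ up to logarithms. Every sensing matrix realizable from the same optics, even one chosen adaptively, incurs $R_q(n/T)^{1-q/2}$.

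## 1 Introduction

In astronomy, fluorescence microscopy and night vision, an image must be recovered from a limited number of photons. The usual description [1, 2, 3] is
$$y\sim\mathrm{Poisson}(TAf^*),\qquad A\succeq0,\qquad A^\top\mathbf 1\preceq\mathbf 1. \tag{1}$$
Here $f^*\in\mathbb R^p_+$ is the scene and $T$ is the intensity. The entrywise constraints on $A$ say that an instrument can neither subtract nor create light.

Li and Raskutti [1] study the weakly sparse class
$$\mathcal F_{p,q,D}=\{f\in\mathbb R^p_+:\ \|f\|_1=1,\ \|\bar D^\top f\|_q^q\le R_q\},\qquad 0<q\le1,$$
where $D$ is an orthonormal basis with constant first column and $\bar D$ holds the other columns. They assume that $A$ has nearly equal entries and satisfies a restricted eigenvalue condition. Over a range of intensities, they show that the Lasso attains the minimax squared error $R_q(\log p/T)^{1-q/2}$. This extends the strictly sparse theory of [2].

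Behind these results is the question of how well *any* physical instrument can do. The constraints in (1) are necessary for an instrument to exist, but they are not sufficient. Light from pixel $j$ crosses an aperture or a medium before it reaches anything we control. It arrives in a state described by a positive semidefinite $n\times n$ matrix $\Gamma_j$ of trace at most one, where $n$ is the number of optical modes.

Put $\Gamma_f=\sum_jf_j\Gamma_j$. For weak incoherent light [4, 5], the number of photons is $\mathrm{Poisson}(T\operatorname{tr}\Gamma_f)$, and each is independently in the state $\Gamma_f/\operatorname{tr}\Gamma_f$. The light is therefore in the state
$$\omega_f=\bigoplus_{N\ge0}e^{-T\operatorname{tr}\Gamma_f}\,\frac{(T\Gamma_f)^{\otimes N}}{N!}. \tag{2}$$

A *measurement* is a family of positive semidefinite operators $M_i$ that sum to the identity. In a state $\omega$ it returns $i$ with probability $\operatorname{tr}(M_i\omega)$. Applying one $n\times n$ measurement to each photon gives (1) with $A_{ij}=\operatorname{tr}(M_i\Gamma_j)$. Conversely, (1) is equivalent to the case of (2) in which $\Gamma_j=\operatorname{diag}(A_{1j},\dots,A_{nj})$.

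When the $\Gamma_j$ do not commute, no measurement extracts all the information. One may also measure many photons jointly, and no sensing matrix describes such a measurement.

A *receiver* is any measurement on $\omega_f$ whose outcome is an estimate $\hat f$. For a class $\mathcal F$ and a seminorm $\|\cdot\|$, we study
$$\mathcal R(T)=\inf\Big\{r:\ \text{some receiver has }\ \sup_{f\in\mathcal F}\mathbb P_f(\|\hat f-f\|>r)\le\tfrac15\Big\}.$$

### 1.1 Our Contributions

- We characterize $\mathcal R(T)$, up to logarithmic factors, for arbitrary optics, convex classes and seminorms.
- We construct a joint measurement that satisfies the oracle inequality of exponential weights for noncommuting observables.
- We deduce that many observables can be estimated at once, with optimal dependence on their number and on the accuracy, up to logarithms of $n$ and $T$.
- For $\ell_q$-balls and random bounded optics, we find the rate up to logarithms and show that all sensing matrices miss it by a power of $n$.

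The lower bound is routine. The difficulty is the upper bound, because the observables that matter cannot be measured separately without destroying one another's information.

Section 2 states the results and Section 3 relates them to earlier work. Section 4 contains the proofs, with two lemmas deferred to the appendix. The letters $c,C$ denote positive absolute constants. From here on, $\preceq$ is the semidefinite order, and an unmarked norm of an operator is the operator norm.

## 2 Assumptions and Main Results

### 2.1 Minimax Lower Bound

**Assumption 2.1.** The class $\mathcal F\subset\mathbb R^p$ is nonempty, compact and convex. The map $f\mapsto\Gamma_f$ is affine, and $\Gamma_f\succeq0$ and $\operatorname{tr}\Gamma_f\le1$ on $\mathcal F$.

For positive semidefinite $a,b$, let
$$\mathrm{KL}(a\|b)=\operatorname{tr}a(\log a-\log b)-\operatorname{tr}a+\operatorname{tr}b.$$
This is infinite unless the range of $a$ lies in that of $b$. Splitting (2) into the photon count and the photon states gives $\mathrm{KL}(\omega_f\|\omega_g)=T\,\mathrm{KL}(\Gamma_f\|\Gamma_g)$.

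**Definition 2.1.** Let $\mathsf e_k(S)$ be the smallest radius for which at most $e^k$ closed $\|\cdot\|$-balls cover $S$. Put
$$B(g,r)=\{f\in\mathcal F:\mathrm{KL}(\Gamma_f\|\Gamma_g)\le r\},\qquad \varepsilon(T)=\sup_{g\in\mathcal F}\ \sup_{k=1,2,\dots}\mathsf e_k\big(B(g,k/T)\big).$$

The function $\varepsilon$ is nonincreasing. By convexity of $\mathrm{KL}$, shrinking $B(g,ar)$ toward $g$ by a factor $a\ge1$ maps it into $B(g,r)$. Hence
$$\varepsilon(T/a)\le a\,\varepsilon(T)\qquad(a\ge1). \tag{3}$$

**Theorem 1.** Under Assumption 2.1, $\mathcal R(T)\ge\varepsilon(T)/16$.

**Remarks:**

- This is the local packing argument of [1, 2], optimized over all packings.
- The quantity $\varepsilon(T)$ involves no measurement. It depends only on the class, the loss and the pairwise divergences of the light.

### 2.2 A Matching Receiver

Write $\Lambda=\log(2nT)$. Our main result says that Theorem 1 is always nearly sharp.

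**Theorem 2.** Let Assumption 2.1 hold.

(a) Suppose that $n\ge2$, that $\operatorname{tr}\Gamma_f=1$ on $\mathcal F$, and that exactly $N\ge1$ photons arrive. With $L=\lceil4\log(2nN)\rceil$, some measurement on $\Gamma_f^{\otimes N}$ satisfies
$$\sup_{f\in\mathcal F}\mathbb E_f\|\hat f-f\|\le9L\,\varepsilon\Big(\frac{N}{10^4L^4}\Big).$$

(b) In the model (2), for every $T\ge1$,
$$\frac{\varepsilon(T)}{16}\le\mathcal R(T)\le C\Lambda\,\varepsilon\Big(\frac{T}{C\Lambda^4}\Big)\le C^2\Lambda^5\,\varepsilon(T).$$

The receiver is built from at most $L$ uses of the following measurement.

**Proposition 1.** Let $b$ range over a finite set. Let $x_b$ be Hermitian with $\|x_b\|\le1/100$, let $c_b$ be real, and let $\pi_b>0$ sum to one. There is a measurement on $t$ photons whose outcome $\gamma$ satisfies, in every state $\rho^{\otimes t}$,
$$\mathbb E\big[t\operatorname{tr}(\rho x_\gamma)-c_\gamma\big]\ \ge\ \max_b\Big[t\operatorname{tr}\rho(x_b-25x_b^2)-c_b-\log\frac1{\pi_b}\Big]-1.$$

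**Corollary 1.** Suppose $\operatorname{tr}\Gamma_f=1$ on $\mathcal F$. Let $O_1,\dots,O_M$ be Hermitian with norm at most one, and let $\|f-g\|=\max_j|\operatorname{tr}O_j(\Gamma_f-\Gamma_g)|$. Then
$$\varepsilon(T)\le\sqrt{\frac{8\log(2M+1)}T},\qquad\text{and for }T\ge1,\qquad \mathcal R(T)\le C\Lambda^3\sqrt{\frac{\log(2M)}T}.$$

**Remarks:**

- Theorem 2 assumes no commutativity, restricted eigenvalue condition or lower bound on the spectrum of $\Gamma_f$.
- In Proposition 1, take $x_b$ proportional to $O_b$, uniform $\pi$ and $c_b=0$. Then $O(\delta^{-2}\log(2M))$ photons find an observable whose mean is, in expectation, within $\delta$ of the largest.
- When $\mathcal F$ is the set of all states, Corollary 1 is the shadow tomography problem [13]. Theorem 2(a) solves it to accuracy $\delta\le1$ with $O\big(\delta^{-2}\log(2M)\log^6(2n\log(2M)/\delta)\big)$ copies.

### 2.3 Weak Sparsity and Random Ensembles

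We now take a noncommuting version of the Bernoulli ensemble in [1]. Let $W_1,\dots,W_p$ be independent symmetric $n\times n$ matrices with zero diagonal and independent uniform signs above it. For a large absolute constant $C_0$, put
$$X_j=\frac{W_j}{C_0\sqrt n},\qquad\Gamma_j=\frac{I+X_j}n.$$

Call a receiver *sequential* if it measures photons one at a time, choosing each measurement from the earlier outcomes. This includes every sensing matrix $A_{ij}=\operatorname{tr}(M_i\Gamma_j)$, with any number of rows.

**Theorem 3.** Let $0<q\le1$, let $\mathcal F=\mathcal F_{p,q,D}$, and use the Euclidean norm. Suppose that
$$C\log p\le n\le\sqrt p,\qquad n^{q/2}\le R_qT^{q/2}\le\frac{cn^2}{\log p},\qquad R_q\Big(\frac nT\Big)^{\frac{1-q}2}\max_{i,j}|D_{ij}|\le\frac1p.$$
With probability at least $1-Ce^{-cn}$ over the ensemble, $\frac1{2n}I\preceq\Gamma_j\preceq\frac3{2n}I$ for all $j$, and the following statements hold.

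(a) Over all receivers,
$$cR_q\Big(\frac1T\Big)^{1-q/2}\le\mathcal R(T)^2\le CR_q\Big(\frac{\Lambda^6\log p}T\Big)^{1-q/2}.$$
The upper bound is attained by a joint measurement followed by a linear program.

(b) For every sequential receiver there is an $f\in\mathcal F$ at which, with probability greater than $1/5$,
$$\|\hat f-f\|_2^2\ge cR_q\Big(\frac nT\Big)^{1-q/2}.$$

**Remarks:**

- For large $p$, the conditions hold with $n=\lfloor\sqrt p\rfloor$, $T=p^4$ and $R_q=n(n/T)^{q/2}$. The gap between (a) and (b) is then a power of $p$.
- As in [1], the last condition keeps the signals used in the lower bound nonnegative.

## 3 Discussion

### 3.1 Dependence on $T$ and $n$

A central finding of [1, 2] is that, for nearly uniform designs, the error is governed by $T$ and not by $n$. Theorem 3 shows that for noncommuting optics this depends on the receiver.

Joint detection retains that law up to logarithms. It also tolerates an effective sparsity $R_qT^{q/2}$ of order $n^2/\log p$, compared with order $n/\log p$ for $n$ commuting modes. Photon-by-photon detection behaves at best as if only $T/n$ photons had arrived. Optimizing the matrix in (1) can therefore leave a polynomial gap to the physical limit.

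### 3.2 Comparison to related results

For a fixed law of the data, local entropy gives minimax rates when the loss is comparable to the testing distance [6, 7]. A two-point modulus gives them for scalar linear functionals [8], and it corresponds to $k=1$ in Definition 2.1. Near-optimal estimators of vector parameters are known for special geometries [9]. General convex models are treated up to polynomial factors in [10].

Quantum limits for imaging are mostly expressed through Fisher information [4, 5]. Sharp finite-sample results concern particular classes and losses, such as full tomography [11]. We know of no earlier characterization for general noncommuting convex models. The factor $n$ in Theorem 3(b) comes from the information trade-off of Gill and Massar [12].

For shadow tomography, Aaronson [13] proved a lower bound of order $\delta^{-2}\min(n^2,\log M)$. Bădescu and O'Donnell [14] gave an upper bound $\tilde O(\delta^{-4}\log^2M\log n)$, through a search procedure that uses $O(\delta^{-2}\log^2M)$ copies. We also recall, without having checked their statements, more recent preprints on this problem. One approach uses repeated pretty-good measurements, and another counts disturbed copies as we do. We claim no priority for that counting device or for Corollary 1 taken alone.

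Several ingredients are borrowed:

- The measurement in Proposition 1 has the integral form of Beigi and Tomamichel [16], applied to the weights of the exponential mechanism [17].
- The link between stability and gentle measurement is due to Aaronson and Rothblum [18]; see also [19].
- Splitting a prior at a small entropy cost is in the spirit of Eldan [20].
- The covering in Corollary 1 comes from online learning of states [15].
- Theorem 3 uses the Dantzig selector [23] and the averaging argument of [22].

### 3.3 Limitations

The powers of $\Lambda$ are not optimized. The receiver of Theorem 2 comes from a minimax argument, and we give no efficient implementation. Theorem 2 needs convexity, so $q<1$ is treated only for the ensemble of Theorem 3.

## 4 Proofs

We use the following standard facts [25, 26]:

- $\log x$ and $-1/x$ are operator monotone, and $\sqrt x$ is operator concave.
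- $\operatorname{tr}e^{a+b}\le\operatorname{tr}(e^ae^b)$ for Hermitian $a,b$ (Golden–Thompson).
- $\mathrm{KL}$ is nonnegative and jointly convex, and it does not increase under measurement.

### 4.1 Proof of Theorem 1

Fix $0<r<\varepsilon(T)$. For some $g$ and $k$, the set $B(g,k/T)$ contains $K>e^k$ points at mutual distance greater than $r$. In particular $K\ge3$.

Shrink these points toward $g$ by a factor $8$. The resulting points $f_j$ are more than $r/8$ apart, and $\mathrm{KL}(\omega_{f_j}\|\omega_g)\le k/8$. Hence the outcome of any receiver carries at most $k/8$ nats about a uniformly chosen index $j$.

By Fano's inequality, the index is misidentified with probability at least
$$1-\frac18-\frac{\log2}{\log3}>\frac15.$$
An error of at most $r/16$ would identify it. So $\mathcal R(T)\ge r/16$. ∎

### 4.2 Proof of Proposition 1

Put $z_b=x_b-25x_b^2$, and let $z_b^{(i)}$ denote $z_b$ acting on photon $i$. Define
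$$E_b=\exp\Big(\sum_{i=1}^tz_b^{(i)}-c_b\Big),\qquad Z=\sum_b\pi_bE_b,\qquad R_\lambda=(Z+\lambda)^{-1}.$$
The measurement is
$$M_b=\pi_b\int_0^\infty R_\lambda E_bR_\lambda\,d\lambda.$$
These operators sum to $\int_0^\infty ZR_\lambda^2\,d\lambda=I$.

For the analysis, enlarge each photon's space so that $\rho$ is the reduced state of a unit vector $\varphi$. Put $\psi=\varphi^{\otimes t}$. Let
$$U=\sum_b\sqrt{\pi_b}\,|b\rangle\otimes E_b^{1/2},\qquad\Psi_\lambda=UR_\lambda\psi,\qquad G_i=\sum_b|b\rangle\langle b|\otimes z_b^{(i)}.$$
Then $U^*U=Z$. The family $\Psi=(\Psi_\lambda)_{\lambda>0}$ is a unit vector in $L^2(d\lambda)$, and its $b$-component has squared norm $\mathbb P(\gamma=b)$.

**Step 1: the selected observable scores well on $\Psi$.** Let $S$ act as $\log E_b-\log\lambda$ on the component $(b,\lambda)$. Operator concavity gives $\sum_b\pi_bE_b^{1/2}\preceq Z^{1/2}$. Therefore
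$$\langle\Psi,e^{-S/2}\Psi\rangle\le\int_0^\infty\lambda^{1/2}\langle\psi,Z^{1/2}R_\lambda^2\psi\rangle\,d\lambda=\int_0^\infty\frac{\sqrt x\,dx}{(1+x)^2}<\sqrt e.$$
By Jensen's inequality, $\langle\Psi,S\Psi\rangle\ge-1$.

Since $\int_0^\infty(1+x)^{-2}\log x\,dx=0$, we also have
$$\int_0^\infty\log\lambda\,\|\Psi_\lambda\|^2\,d\lambda=\langle\psi,(\log Z)\psi\rangle.$$
Finally, $\log Z\succeq\log(\pi_bE_b)$ for every $b$. Together these give
$$\sum_i\langle\Psi,G_i\Psi\rangle-\mathbb Ec_\gamma\ \ge\ \max_b\big[t\operatorname{tr}(\rho z_b)-c_b+\log\pi_b\big]-1. \tag{4}$$

**Step 2: each photon is barely disturbed.** Fix $i$ and write $G=G_i$. Let $P$ project photon $i$ onto $\varphi$, and let $Q=I-P$.

Write $U=e^{G/2}U_0$, where $U_0$ acts trivially on photon $i$. Put
$$R^0_\lambda=(U_0^*U_0+\lambda)^{-1},\qquad\Pi_\lambda=U_0R^0_\lambda U_0^*,$$
so that $0\preceq\Pi_\lambda\preceq I$. The resolvent identity reads
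$$R^0_\lambda=R_\lambda+R^0_\lambda U_0^*(e^G-I)U_0R_\lambda.$$
Multiplying on the left by $U_0$ and applying both sides to $\psi$ gives
$$U_0R^0_\lambda\psi=e^{-G/2}\Psi_\lambda+\Pi_\lambda\big(e^{G/2}-e^{-G/2}\big)\Psi_\lambda.$$
On the left side photon $i$ is still in the state $\varphi$, so $Q$ annihilates that side. Hence
$$Q\Psi_\lambda=Q\big(I-e^{-G/2}\big)\Psi_\lambda-Q\Pi_\lambda\big(e^{G/2}-e^{-G/2}\big)\Psi_\lambda.$$

For $|x|\le1$ we have $|1-e^{-x/2}|\le0.7|x|$ and $|2\sinh(x/2)|\le1.1|x|$. Since $\|G\|\le1/4$, it follows that $\|Q\Psi_\lambda\|\le2\|G\Psi_\lambda\|$. Integrating over $\lambda$,
$$\|Q\Psi\|\le2\|G\Psi\|. \tag{5}$$

**Step 3: the score on $\Psi$ is close to the true score.** Put $w=\mathbb E\operatorname{tr}(\rho z_\gamma^2)$. On the $b$-component, $PG^2P=\operatorname{tr}(\rho z_b^2)P$. Thus $\|GP\Psi\|^2\le w$. By (5),
$$\|G\Psi\|\le\sqrt w+\tfrac14\|Q\Psi\|\le\sqrt w+\tfrac12\|G\Psi\|.$$
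So $\|G\Psi\|\le2\sqrt w$ and $\|Q\Psi\|\le4\sqrt w$.

Let $\tilde G$ be obtained from $G$ by subtracting $\operatorname{tr}(\rho z_b)$ on the $b$-component. Then $P\tilde GP=0$, $\|\tilde GP\Psi\|^2\le w$ and $\|\tilde G\|\le1/2$. Therefore
$$\langle\Psi,G\Psi\rangle-\mathbb E\operatorname{tr}(\rho z_\gamma)=2\operatorname{Re}\langle Q\Psi,\tilde GP\Psi\rangle+\langle Q\Psi,\tilde GQ\Psi\rangle\le8w+8w.$$

Since $\|x_b\|\le1/100$, we have $16z_b^2\preceq25x_b^2$, that is, $z_b+16z_b^2\preceq x_b$. Thus $\langle\Psi,G_i\Psi\rangle\le\mathbb E\operatorname{tr}(\rho x_\gamma)$ for every $i$. Substituting into (4) completes the proof. ∎

### 4.3 Proof of Theorem 2

We first bound the Bayes risk for an arbitrary finitely supported prior. Joint measurements bring the posterior to a form in which no short label describes much of the state. Repeated quantization then shows that such a posterior is concentrated.

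For part (a), put
$$T_0=\frac N{10^4L^4},\qquad\varepsilon=\varepsilon(T_0),\qquad\kappa=\frac1{4L},\qquad t=\lfloor N/L\rfloor.$$
Note that $L\ge6$ and $2nN\le e^{L/4}$.

**Step 1: preparation.** For $f,g\in\mathcal F$, let $a=\max\{1,T_0\mathrm{KL}(\Gamma_f\|\Gamma_g)\}$. The segment from $g$ to $g+(f-g)/a$ lies in $B(g,1/T_0)$, so two balls of radius $\varepsilon$ cover it. Hence, whenever the divergence is finite,
$$\|f-g\|\le4\varepsilon\max\{1,T_0\mathrm{KL}(\Gamma_f\|\Gamma_g)\}. \tag{6}$$

Restrict all matrices to the span of the ranges of the $\Gamma_f$, and let $f_0$ maximize $\det\Gamma_f$. By convexity $\Gamma_{f_0}$ is invertible. First-order optimality gives $\operatorname{tr}(\Gamma_{f_0}^{-1}\Gamma_f)\le n$. Thus $\Gamma_f\preceq n\Gamma_{f_0}$ and $\mathrm{KL}(\Gamma_f\|\Gamma_{f_0})\le\log n$.

If $N<L$ or $\varepsilon=0$, then (6) shows that $\hat f=f_0$ suffices. So assume $t\ge N/(2L)$ and $\varepsilon>0$.

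Replace each photon, independently with probability $1/2$, by one in the state $\Gamma_{f_0}$. The photons are now in the state
$$v_f=\Gamma_u,\qquad u=(f+f_0)/2\in\mathcal F.$$
Any two averages $a,m$ of the states $v_f$ are invertible and satisfy
$$a\preceq(n+1)m,\qquad\|\log a-\log m\|\le\log(n+1). \tag{7}$$

**Step 2: a potential.** Let $f$ have a finitely supported law $\nu$. A *label* is a finite-valued random variable $\beta$ jointly distributed with $f$. Write $H(\beta)$ for its Shannon entropy, and put
$$m=\mathbb Ev_f,\qquad m_\beta=\mathbb E[v_f\mid\beta],\qquad V(\beta)=\mathbb E\,\mathrm{KL}(m_\beta\|m).$$
Define
$$\Delta_\tau(\nu)=\sup_\beta\,[\tau V(\beta)-H(\beta)].$$
This is nondecreasing in $\tau$, and by (7) it lies in $[0,\tau\log(n+1)]$. We write $\nu_\gamma$ for the law of $f$ given $\gamma$.

**Lemma 1.** Let $0<\tau\le8T_0$ and $\tau'=(1-2\kappa)\tau$. For every finitely supported $\nu$, some measurement on $v_f^{\otimes t}$ has a finite-valued outcome $\gamma$ with
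$$\mathbb E\,\Delta_\tau(\nu_\gamma)\le\Delta_\tau(\nu)-\Delta_{\tau'}(\nu)+3\kappa.$$

The proof is in the appendix.

**Step 3: reducing the potential.** Start with $\tau=8T_0$ and an empty record $\alpha$ of outcomes. Write $a=\mathbb E\Delta_\tau(\nu_\alpha)$ for the current potential. Perform the following step $L$ times.

- If $\mathbb E\Delta_{\tau'}(\nu_\alpha)\le a/2$, replace $\tau$ by $\tau'$.
- Otherwise, apply Lemma 1 to $\nu_\alpha$ with $t$ fresh photons, and append the outcome to $\alpha$.

In either case the new potential is at most $a/2+3\kappa$. At most $N$ photons are used, and the final $\tau$ is at least $8T_0(1-2\kappa)^L\ge4T_0$. The initial potential is at most $N\log(n+1)\le2^{L-1}$. At the end, therefore,
$$\mathbb E\,\Delta_{4T_0}(\nu_\alpha)\le\tfrac12+6\kappa\le1. \tag{8}$$

**Step 4: the posterior is concentrated.** Let $\bar u=\mathbb E[u\mid\alpha]$ and $u_0=u$. We define $u_1,\dots,u_L$ recursively, and write
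$$\xi_j=T_0\,\mathbb E\,\mathrm{KL}(\Gamma_{u_j}\|\Gamma_{\bar u}).$$

For each value of $\alpha$ and each integer $k\ge1$, fix a cover of $B(\bar u,k/T_0)$ by at most $e^k$ balls of radius $\varepsilon$. Given $u_j$, take
$$k=\max\{1,\lceil T_0\mathrm{KL}(\Gamma_{u_j}\|\Gamma_{\bar u})\rceil\}.$$
Let $\beta_j$ record $k$ and the first ball of the $k$th cover that contains $u_j$. The weights $2^{-k}e^{-k}$, summed over all balls in all covers, total at most one. Hence
$$H(\beta_j\mid\alpha)\le(1+\log2)\,\mathbb Ek\le2(1+\xi_j).$$

Put $u_{j+1}=\mathbb E[u\mid\alpha,\beta_j]$, which lies in $\mathcal F$ by convexity. By the tower property, $u_{j+1}=\mathbb E[u_j\mid\alpha,\beta_j]$. So $u_{j+1}$ lies in the same ball as $u_j$, and
$$\|u_j-u_{j+1}\|\le2\varepsilon.$$

Now use the label $\beta_j$ in the definition of $\Delta_{4T_0}(\nu_\alpha)$. By (8),
$$4\xi_{j+1}\le H(\beta_j\mid\alpha)+1\le2\xi_j+3.$$
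Since $\xi_0\le N\log(n+1)\le2^{L-1}$, we obtain $\xi_L\le2$. Then (6) gives $\mathbb E\|u_L-\bar u\|\le12\varepsilon$. Adding the increments,
$$\mathbb E\big\|f-\mathbb E[f\mid\alpha]\big\|=2\,\mathbb E\|u-\bar u\|\le2(2L+12)\varepsilon\le8L\varepsilon.$$

**Step 5: removing the prior.** Round the estimate to a fixed finite $L\varepsilon$-net of $\mathcal F$. Every finitely supported prior then admits a measurement with outcomes in this net and Bayes risk at most $9L\varepsilon$.

Measurements on $N$ photons with these outcomes form a compact convex set. The risk is affine in the measurement and in the prior. By the minimax theorem, a single measurement has risk at most $9L\varepsilon$ at every $f$. This proves (a).

**Step 6: Poisson light.** Let $N=\lceil10T^2\rceil$ and $\eta=T/N$. Assign the photons independently and uniformly to $N$ groups. The groups are independent, and their sizes are Poisson with mean $\eta\operatorname{tr}\Gamma_f$.

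From each group, keep the photon if there is exactly one. Otherwise output a fixed state in one extra dimension. The result is within trace distance $N\eta^2\le1/10$ of $\rho_f^{\otimes N}$, where
$$\rho_f=(1-\eta\operatorname{tr}\Gamma_f)\oplus\eta\Gamma_f.$$

The map $f\mapsto\rho_f$ is affine, has unit trace, and satisfies $\mathrm{KL}(\rho_f\|\rho_g)\ge\eta\,\mathrm{KL}(\Gamma_f\|\Gamma_g)$. Its local entropy number at any intensity $s$ is therefore at most $\varepsilon(\eta s)$.

Apply (a) in dimension $n+1$, so that $L\le C\Lambda$. By Markov's inequality, the error exceeds $90L\,\varepsilon(T/(10^4L^4))$ with probability at most $1/10+1/10$. Theorem 1 and (3) give the remaining inequalities in (b). ∎

### 4.4 Proof of Corollary 1

Put $r^2=2\log(2M+1)/T$. Let $f\in B(g,k/T)$, and work on the range of $\Gamma_g$.

Start from $\sigma=\Gamma_g$. Whenever some $O\in\{\pm O_j\}$ has $\operatorname{tr}O(\Gamma_f-\sigma)>r$, replace $\sigma$ by the normalization of $\exp(\log\sigma+rO)$. By Golden–Thompson and Hoeffding's lemma, $\mathrm{KL}(\Gamma_f\|\sigma)$ changes by at most
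$$-r\operatorname{tr}(O\Gamma_f)+\log\operatorname{tr}(\sigma e^{rO})\le-r\operatorname{tr}O(\Gamma_f-\sigma)+r^2/2<-r^2/2.$$

So there are at most $k/\log(2M+1)$ updates, and at most $e^k$ possible final states. Two signals with the same final state are within $2r$ of each other. Hence $\varepsilon(T)\le2r$, and Theorem 2(b) gives the bound on $\mathcal R(T)$. ∎

### 4.5 Proof of Theorem 3

Put $Y_j=\sum_iD_{ij}X_i$ and $\theta=D^\top f$. For $f$ in the simplex, $\Gamma_f=(I+\sum_j\theta_jY_j)/n$.

Let $\Xi$ be the $\binom n2\times p$ sign matrix whose $j$th column lists the entries of $W_j$ above the diagonal. Define the Gram matrix
$$\Sigma_{jl}=\frac{\operatorname{tr}(Y_jY_l)}n,\qquad\text{so that}\qquad\Sigma=\frac{2(\Xi D)^\top(\Xi D)}{C_0^2n^2}.$$

An $a\times b$ matrix with independent centered sub-Gaussian entries of parameter $O(1)$ has norm $O(\sqrt a+\sqrt b+s)$ with probability at least $1-2e^{-s^2}$. The same holds for symmetric matrices [24, Section 4.4]. Thus, with the stated probability,
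$$\|X_j\|\le\tfrac12,\qquad\|Y_j\|\le1\quad\text{for all }j,\qquad\|\Xi\|\le C\sqrt p. \tag{9}$$

Theorem 3 of [1] concerns an $m\times p$ matrix $B$ with independent isotropic sub-Gaussian rows. With probability at least $1-Ce^{-cm}$, it gives
$$\frac{\|Bx\|_2}{\sqrt m}\ge\frac{\|x\|_2}4-C\sqrt{\frac{\log p}m}\,\|x\|_1\qquad\text{for all }x.$$
Taking $B=\Xi D$ yields
$$\|x\|_2^2\le C\,x^\top\Sigma x+C\,\frac{\log p}{n^2}\|x\|_1^2\qquad\text{for all }x. \tag{10}$$
We work on the event that (9) and (10) hold.

**Upper bound.** The hypotheses imply $T\ge1$. Apply Corollary 1 on the whole simplex with $O_j=Y_j$. Since $\operatorname{tr}(Y_j\Gamma_f)=(\Sigma\theta)_j$, we obtain $\tilde\theta$ such that, with probability at least $4/5$,
$$\|\Sigma(\tilde\theta-\theta)\|_\infty\le\lambda:=C\Lambda^3\sqrt{\log p/T}.$$

Let $\hat\theta$ minimize $\|\vartheta\|_1$ subject to $\vartheta_1=\theta_1$ and $\|\Sigma(\vartheta-\tilde\theta)\|_\infty\le\lambda$. The coefficient $\theta_1$ is known, because $\|f\|_1=1$. Put $\hat f=D\hat\theta$, $x=\hat\theta-\theta$ and $s=R_q\lambda^{-q}$.

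Among the coordinates $j\ge2$ of $\theta$, at most $s$ exceed $\lambda$ in magnitude. The others have total magnitude at most $s\lambda$. Since $\theta$ is feasible, $\|\hat\theta\|_1\le\|\theta\|_1$, and therefore
$$\|x\|_1\le2\sqrt s\,\|x\|_2+2s\lambda,\qquad x^\top\Sigma x\le2\lambda\|x\|_1.$$
Insert these into (10), and use $s\le R_qT^{q/2}\le cn^2/\log p$ to absorb the quadratic term. This gives $\|x\|_2^2\le Cs\lambda^2=CR_q\lambda^{2-q}$.

**Lower bounds.** Fix a small absolute constant $c_0$. Take $a=c_0/\sqrt T$ for arbitrary receivers, and $a=c_0\sqrt{n/T}$ for sequential ones. Let $k=\lfloor R_qa^{-q}\rfloor$. The hypotheses give $1\le k\le p/2$.

Choose $k$ disjoint blocks in $\{2,\dots,p\}$ of a common size $b\ge p/(4k)$. Independently for each block, leave it empty with probability $1/2$. Otherwise set one uniformly chosen coordinate of $\theta$ in the block equal to $a$. All other coordinates $j\ge2$ are zero. Every resulting signal lies in $\mathcal F_{p,q,D}$, because $ka^q\le R_q$ and $ka\max|D_{ij}|\le1/p$.

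Let $K_r$ be the divergence of the outcome law given that block $r$ is empty from the outcome law given that it is occupied. We claim that the average of the $K_r$ is at most $Cc_0^2$.

For an arbitrary receiver, use the second inequality of Lemma 2 below and $\Gamma_f\succeq I/(2n)$. Adding $a$ to $\theta_j$ changes $\omega_f$ by a divergence of at most $2Ta^2\|Y_j\|_F^2/n\le2Ta^2$. Joint convexity gives the claim.

For a sequential receiver, consider one photon measured with $(M_i)$. Adding $a$ to $\theta_j$ changes its outcome law by a divergence of at most $a^2I_j$, where
$$I_j=\frac2n\sum_i\frac{\operatorname{tr}(M_iY_j)^2}{\operatorname{tr}M_i}.$$
By (9), every $M\succeq0$ satisfies
$$\sum_j\operatorname{tr}(MY_j)^2=\sum_j\operatorname{tr}(MX_j)^2\le\frac{Cp}n\|M\|_F^2\le\frac{Cp}n(\operatorname{tr}M)^2.$$
Since $\sum_i\operatorname{tr}M_i=n$, it follows that $\sum_jI_j\le Cp/n$.

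The number of photons has mean $T$ and does not depend on $f$. Conditioning on an empty block at most doubles the expectation of a nonnegative variable. So joint convexity and the chain rule give
$$\sum_rK_r\le\frac{2a^2}b\,\mathbb E\sum_{\text{photons}}\sum_jI_j\le\frac{CkTa^2}n.$$
This proves the claim in the second case.

Declare a block occupied if $D^\top\hat f$ has Euclidean norm greater than $a/2$ on it. For small $c_0$, Pinsker's inequality shows that the expected fraction of wrong declarations is at least $0.45$. Hence at least a quarter are wrong with probability at least $0.2/0.75>1/5$.

Each wrong declaration costs at least $a^2/4$ in squared error. On this event,
$$\|\hat f-f\|_2^2\ge ka^2/16\ge R_qa^{2-q}/32.$$
The two choices of $a$ give the two lower bounds. ∎

## 5 Appendix

### 5.1 A variance inequality

**Lemma 2.** Let $a,m$ be positive definite with unit trace, let $a\preceq(n+1)m$, and let $L\ge2$. Then
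$$\operatorname{tr}a(\log a-\log m)^2\le(2+L)\,\mathrm{KL}(a\|m)+(n+1)L^2e^{-L}.$$
Also, without the order assumption, $\mathrm{KL}(a\|m)\le\operatorname{tr}[(a-m)^2m^{-1}]$.

*Proof.* We use the construction of Nussbaum and Szkoła [21]. Let $(a_i,\phi_i)$ and $(m_j,\chi_j)$ be the eigenvalues and eigenvectors of $a$ and $m$. Let $\zeta=\log(a_i/m_j)$ with probability $a_i|\langle\phi_i,\chi_j\rangle|^2$. Then
$$\mathbb E\zeta=\mathrm{KL}(a\|m),\quad\mathbb E\zeta^2=\operatorname{tr}a(\log a-\log m)^2,\quad\mathbb Ee^{-\zeta}=1,\quad\mathbb Ee^{\zeta}=\operatorname{tr}(a^2m^{-1}).$$
The second claim follows from $\zeta\le e^\zeta-1$.

For the first claim, $m^{-1}\preceq(n+1)a^{-1}$ gives $\mathbb Ee^\zeta\le n+1$. The function $\zeta-1+e^{-\zeta}$ is at least $\zeta^2/2$ for $\zeta\le0$, and at least $\zeta^2/(2+\zeta)$ for $\zeta\ge0$. For $\zeta>L$ we have $\zeta^2\le L^2e^{\zeta-L}$. So in all cases
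$$\zeta^2\le(2+L)(\zeta-1+e^{-\zeta})+L^2e^{\zeta-L}.$$
Taking expectations proves the claim. ∎

### 5.2 Proof of Lemma 1

Choose a label $\beta$ with
$$\tau'V(\beta)-H(\beta)\ge\max\{0,\Delta_{\tau'}(\nu)-\kappa\}.$$
Let $\pi$ be its law, and put $h_b=\log m_b-\log m$ and $s=\tau/(\kappa t)$. The bounds $\tau\le8T_0$, $t\ge N/(2L)$ and $L\ge6$ give
$$25s(2+L)\le\kappa.$$
By (7), this implies $\|sh_b\|\le1/100$.

Apply Proposition 1 with $x_b=sh_b$ and $c_b=\kappa^{-1}\log(1/\pi_b)$, and multiply the conclusion by $\kappa$. For every $f$ and $b$,
$$\mathbb E\Big[\tau\operatorname{tr}(v_fh_\gamma)-\log\frac1{\pi_\gamma}\,\Big|\,f\Big]\ge\tau\operatorname{tr}(v_fh_b)-25s\tau\operatorname{tr}(v_fh_b^2)-(1+\kappa)\log\frac1{\pi_b}-\kappa.$$
Set $b=\beta$ and average over $(f,\beta)$.

For the left side, let $m'_\gamma=\mathbb E[v_f\mid\gamma]$. Then
$$\mathbb E\operatorname{tr}(v_fh_\gamma)=V(\gamma)-\mathbb E\,\mathrm{KL}(m'_\gamma\|m_\gamma)\le V(\gamma),\qquad\mathbb E\log\frac1{\pi_\gamma}\ge H(\gamma).$$
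Here $m_\gamma$ denotes $m_b$ evaluated at $b=\gamma$.

For the right side, $\mathbb E\operatorname{tr}(v_fh_\beta)=V(\beta)$. By Lemma 2,
$$25s\tau\,\mathbb E\operatorname{tr}(v_fh_\beta^2)=25s\tau\,\mathbb E\operatorname{tr}(m_\beta h_\beta^2)\le\kappa\tau V(\beta)+\kappa N(n+1)Le^{-L}.$$
The last term is at most $\kappa$, because $2nN\le e^{L/4}$. Consequently,
$$\begin{aligned}\tau V(\gamma)-H(\gamma)&\ge(1-\kappa)\tau V(\beta)-(1+\kappa)H(\beta)-2\kappa\\&\ge(1+\kappa)\big[\tau'V(\beta)-H(\beta)\big]-2\kappa\\&\ge\Delta_{\tau'}(\nu)-3\kappa.\end{aligned}$$

Finally, $V(\beta)=\mathbb E\operatorname{tr}(m_\beta\log m_\beta)-\operatorname{tr}(m\log m)$. So $V$, like $H$, obeys the chain rule when a label is refined. Refining $\gamma$ by a nearly optimal label for each $\nu_\gamma$ gives
$$\Delta_\tau(\nu)\ge\tau V(\gamma)-H(\gamma)+\mathbb E\,\Delta_\tau(\nu_\gamma).$$
Combining this with the lower bound on $\tau V(\gamma)-H(\gamma)$ proves the lemma. ∎
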